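\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb C}{\mathbb P}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\Emb}{{\rm Emb}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\id}{{\rm id}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tJ}{\widetilde J}
\newcommand{\tC}{\widetilde C}
\newcommand{\NI}{\noindent}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Symplectic balls in four-manifolds with $b^+>1$]
{The homotopy type of spaces of symplectic balls in four-manifolds with $b^+>1$}
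\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The known results on the homotopy type of spaces of symplectic balls in closed $4$-manifolds rest on holomorphic curves through generic points, which the Gromov invariants provide only when $b^+=1$. We obtain such results for $b^+>1$. Let $M$ be a minimal symplectic $4$-manifold whose Seiberg--Witten basic classes span a subspace with $b^+$ positive directions. We prove that deformation implies isotopy for symplectic forms on $M$ whose class is near the canonical class. For forms in the canonical class, we prove that ball packings are unique up to isotopy below an explicit threshold, and that the space of packings by small balls has the weak homotopy type of a space of symplectic frames. We construct such a manifold with $b^+=7$. In an arbitrary closed symplectic $4$-manifold, we show that a small ball is isotopic to a standard one as soon as it can be moved off a fixed neighborhood of finitely many surfaces.
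\end{abstract}

\maketitle

\bigskip
\NI
Subject classification: 53D35, 57R17, 57R57, 32Q65.

\section{Introduction and preliminaries}\label{se:intro}

We start with the notation and the earlier results. Let $(M,\om)$ be a closed connected symplectic $4$-manifold. For $\bc=(c_1,\dots,c_k)$, let $B(\bc)$ be the disjoint union of the closed balls $B^4(c_j)\subset(\R^4,\om_0)$ of capacities $c_j=\pi r_j^2$. Write $\Emb_\om(\bc,M)$ for the space of symplectic embeddings of $B(\bc)$ in $M$, with the $C^\infty$-topology, and $\Im\Emb_\om(\bc,M)$ for its quotient by $\prod_j\Symp(B^4(c_j))$. Taking derivatives at the centers defines a map
$$
{\rm jet}:\Emb_\om(\bc,M)\longrightarrow \Fr_k(M)
$$
to the space of $k$-tuples of symplectic frames based at distinct points of $M$.

McDuff \cite{Mc} proved that $\Emb_\om(\bc,M)$ is connected when $M$ is not of Seiberg--Witten simple type. She deduced this from the fact that, on such a manifold, cohomologous symplectic forms which are deformation equivalent are isotopic. Li and Liu \cite{LL} extended her theorem to all manifolds with $b^+=1$. For one ball in $S^2\times S^2$, Lalonde and Pinsonnault \cite{LP} showed that ${\rm jet}$ is a homotopy equivalence below a critical capacity. The homotopy type above that capacity was computed in \cite{AL,ALP}. More recently, Anjos, K\c{e}dra and Pinsonnault \cite{AKP} proved that ${\rm jet}$ is an equivalence for any number of balls in $\CP^2$ with $\sum c_j<1$. They ask whether small balls behave like points in a general closed $4$-manifold, and note that the question is wide open even for one ball. The difficulty is that a ball of small capacity need not be small in any metric sense.

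All these proofs inflate the symplectic form along holomorphic curves that pass through the centers of the balls. When $b^+>1$, the manifold has simple type \cite{T3} and the Gromov invariants give no such curve. Uniqueness is then known inside special families, such as the K\"ahler-type embeddings of Entov and Verbitsky \cite{EV2} and the holomorphically tamed forms of Li and Ning \cite{LN}. As far as we know, there was no closed manifold with $b^+>1$, and no capacity however small, for which the space of all symplectic balls was known to be connected. Nor was there a class of symplectic forms on such a manifold in which deformation was known to imply isotopy. This paper gives the first results of both kinds.

Suppose that $b^+(M)>1$. We identify $H_2(M;\R)$ with $H^2(M;\R)$, and all symplectic forms are understood to induce the given orientation. Put
$$
\|b\|=\max_\kappa|\kappa\cdot b|,\qquad \rho(M)=\inf\{\,\|b\| : b\in H^2(M;\R),\ b^2=1\,\},
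$$
where $\kappa$ runs over the Seiberg--Witten basic classes. We say that $M$ is {\em full} if the span of the basic classes contains a positive definite subspace of dimension $b^+(M)$. In that case $\|b\|>0$ whenever $b\neq0$ and $b^2\ge0$, so that $\rho(M)>0$ by compactness. Fullness and $\rho(M)$ depend only on the oriented smooth manifold. We call $M$ {\em minimal} if it contains no smoothly embedded sphere of square $-1$. We call a symplectic form {\em canonical} if its cohomology class is its canonical class $K=-c_1$. Our main results are the following two theorems.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected symplectic $4$-manifold with $b^+>1$ which is minimal and full, and let $\rho=\rho(M)$.

\smallskip\NI
1.a) Every deformation class of symplectic forms on $M$ contains a canonical form, which is unique up to isotopy. More generally, if $K$ is the canonical class of the deformation class, there is an open convex cone $\cO\ni K$ in $H^2(M;\R)$ such that the deformation class contains exactly one isotopy class of forms in each $a\in\cO$.

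\smallskip\NI
1.b) If $\om$ is canonical and $\sum c_j^2<\rho^2$, then $\Emb_\om(\bc,M)$ is non-empty and path connected. In particular the blow-up of $(M,\om)$ with capacities $\bc$ is unique up to symplectomorphism.

\smallskip\NI
1.c) If $\om$ is canonical and $\sum c_j<\frac12\min(1,\rho)$, then
$$
{\rm jet}:\Emb_\om(\bc,M)\longrightarrow\Fr_k(M)
$$
is a weak homotopy equivalence. Hence $\Im\Emb_\om(\bc,M)$ is weakly equivalent to the configuration space of $k$ ordered points in $M$.

\smallskip\NI
Moreover, these hypotheses can be satisfied:

\smallskip\NI
2) There is a closed, minimal and full symplectic $4$-manifold $M$ with $b^+(M)=7$ and $\rho(M)\ge1$.
\end{thm}

\begin{thm}\label{thm:general}
Let $(M,\om)$ be any closed connected symplectic $4$-manifold. Let $Z\subset M$ be a compact set whose interior contains closed oriented surfaces that span $H_2(M;\R)$. There is an $\eps>0$ such that the following holds whenever $\sum c_j<\eps$. If $Q$ is a closed manifold and two maps $Q\to\Emb_\om(\bc,M\setminus Z)$ have jets that are homotopic in $\Fr_k(M\setminus Z)$, then they are homotopic in $\Emb_\om(\bc,M)$.
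\end{thm}

One may take for $Z$ an arbitrarily thin regular neighborhood of finitely many surfaces, so that $M\setminus Z$ is connected. Theorem~\ref{thm:general} then says that a small ball is isotopic to a standard ball of $M\setminus Z$ if and only if it can be displaced from $Z$.

These theorems do not settle the connectedness problem for all manifolds with $b^+>1$. Fullness is a strong condition. It fails for every K\"ahler surface with $p_g>0$, whose basic classes are of type $(1,1)$. Even for full manifolds we say nothing about capacities beyond the range in 1.b).

We close the introduction with an outline of the method. No curve through the centers is used. Given an almost complex structure $J$, we ask which classes on the blow-up contain a form that tames the lift of $J$. By Sullivan's duality \cite{Su}, the obstructions are closed positive currents. In \S\ref{se:cone} we show that they reduce to curves of negative square and to ``nef'' classes, which have non-negative square and are limits of symplectic classes. The analysis there adapts the estimates of \cite{OAI}. In \S\ref{se:balls} we turn families of taming classes into families of balls, following McDuff and Polterovich \cite{MP}. When $b^+=1$, a nef class cannot obstruct a small ball, by the light cone lemma. When $b^+>1$, that lemma is false. The main point of \S\ref{se:homtype} is that, on a full manifold, Taubes' inequalities for the basic classes can take its place, uniformly in $J$. In \S\ref{se:example} we construct a full manifold by rationally blowing down thirteen chains of spheres in a blow-up of the elliptic surface $E(4)$.

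\section{The taming cone of an almost complex structure}\label{se:cone}

In this section $X$ is a closed connected $4$-manifold and $J$ is an almost complex structure tamed by at least one symplectic form. Let $\cK(J)\subset H^2(X;\R)$ be the open convex cone of the classes of all such forms. A {\em curve} is the image of a somewhere injective $J$-holomorphic map defined on a closed connected Riemann surface.

Our goal is the description of $\cK(J)$ in Proposition~\ref{prop:NM}. It is modelled on the Nakai--Moishezon criteria of Buchdahl and Lamari for complex surfaces \cite{Bu,La} and of Zhang for rational manifolds \cite{Zh}. Lemma~\ref{le:pairing} is a version for closed currents of the angular estimate of \cite{OAI}. Lemma~\ref{le:split} refines the splitting theorem of that paper, and the Cauchy--Schwarz argument in its proof comes from there. We include proofs, since they are short in our setting.

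Fix a Hermitian metric $g$, with distance $d$, Levi-Civita connection $\nabla$ and fundamental form $F=g(J\cdot,\cdot)$. Let $\cC\to X$ be the bundle of bivectors $\xi=e\wedge Je$ with $|e|=1$. A {\em positive cycle} is a functional on $2$-forms
$$
T(\alpha)=\int_{\cC}\alpha_x(\xi)\,d\lambda(x,\xi)
$$
that vanishes on exact forms, where $\lambda$ is a finite positive measure. We write $\mu$ for the projection of $\lambda$ to $X$, and $[T]\in H^2(X;\R)$ for the class of $T$. Since $J$ is tamed, $[T]\neq0$ unless $\lambda=0$. Let $\cN(J)$ be the set of classes of positive cycles. It contains the classes of curves.

\begin{lemma}[Sullivan]\label{le:sullivan}
A class $a$ lies in $\cK(J)$ if and only if $a\cdot b>0$ for all non-zero $b\in\cN(J)$. It lies in $\overline{\cK(J)}$ if and only if $a\cdot b\ge0$ for all $b\in\cN(J)$.
\end{lemma}

\begin{proof}
Both conditions are clearly necessary. If $a\notin\cK(J)$, the forms in the class $a$ define an affine subspace of $C^0(\cC)$ that misses the open cone of positive functions. By Hahn--Banach, there is a probability measure on $\cC$ that is non-positive on this subspace. It vanishes on exact forms, so it defines a non-zero positive cycle $T$ with $a\cdot[T]\le0$. For the second assertion, apply the first to $a+\eps a_0$ with $a_0\in\cK(J)$.
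\end{proof}

For a vector field $V$ one has $(L_VF)(\xi)=\dv_\xi V$, because $(\nabla_VF)(e,Je)=0$. Cartan's formula therefore gives, for every positive cycle,
\begin{equation}\label{eq:firstvar}
\Big|\int\dv_\xi V\,d\lambda\Big|=\Big|\int dF(V,e,Je)\,d\lambda\Big|\le C\int|V^\perp|\,d\lambda ,
\end{equation}
where $\perp$ denotes the component normal to the plane $\xi$. Thus $\lambda$ is a $2$-varifold of bounded mean curvature. By the monotonicity formula \cite{Al,Si}, the density
$$
\nu(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\pi r^2}
$$
exists at every point. Moreover, with $d_x=d(x,\cdot)$, we have for all $x$ and all small $r$
\begin{equation}\label{eq:mono}
\mu(B_r(x))\le Cr^2,\qquad \int_{B_r(x)}\frac{|(\nabla d_x)^\perp|^2}{d_x^2}\,d\lambda\le C .
\end{equation}

For nearby points $x,y$, let $P$ be parallel transport from $y$ to $x$ along the short geodesic. For $\xi\in\cC_x$ and $\xi'\in\cC_y$, put $\theta=|\xi-P\xi'|$.

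\begin{lemma}\label{le:pairing}
For positive cycles $T,T'$ and all small $r$,
$$
[T]\cdot[T']\ \ge\ \frac1{Cr^{4}}\iint_{d<r}\theta^2\,d\lambda\,d\lambda'\ -\ \frac{C}{r^{2}}\,(\mu\times\mu')\{d<2r\}.
$$
\end{lemma}

\begin{proof}
Let $w$ be the tautological vector on the total space of $TX$. The Mathai--Quillen construction \cite[\S1.6]{BGV}, applied with a compactly supported profile, gives a Thom form
$$
\chi(|w|^2)\,{\rm vol}(\nabla w)+\Phi'
$$
supported in $\{|w|<2\}$. Here $\chi\ge0$ is positive on $[0,1]$, and $\Phi'$ is a sum of curvature terms of degree at most two in $\nabla w$. Pull this form back to $X\times X$ by $w=r^{-1}\exp_x^{-1}y$. The result $\Phi_r$ is closed and dual to the diagonal, so $[T]\cdot[T']=\iint\Phi_r(\xi\wedge\xi')\,d\lambda\,d\lambda'$.

The terms coming from $\Phi'$ are $O(r^{-2})$. The covariant derivative of $\exp_x^{-1}y$ in the direction $(u,v)$ is $Pv-u$, up to an error $O(d^2)$. So the remaining term is
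$$
r^{-4}\chi(d^2/r^2)\big(\langle\xi,*P\xi'\rangle+O(d^2)\big).
$$
The self-dual and anti-self-dual parts of a unit simple bivector both have norm $1/\sqrt2$. Hence
$$
\langle\xi,*P\xi'\rangle=\tfrac12\theta^2-|\xi^+-P\xi'^+|^2 .
$$
Finally $\xi^+=\frac12F_x$ and $\xi'^+=\frac12F_y$, so the last term is $O(d^2)$.
\end{proof}

\begin{lemma}\label{le:split}
If $T$ is a positive cycle with density $\nu$, and $\varphi\ge0$ is a bounded Borel function, then $\varphi(\nu)T$ is a positive cycle.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi\ge0$ supported in $(-\infty,1)$ with $\int_{\R^2}\chi(|z|^2)\,dz=1$, and set
$$
u_r(x)=r^{-2}\int\chi\big(d(x,y)^2/r^2\big)\,d\mu(y).
$$
These functions are smooth and uniformly bounded, and they converge pointwise to $\nu$. We claim that
\begin{equation}\label{eq:tangential}
\int\big|\,du_r|_\xi\,\big|\,d\lambda(x,\xi)\longrightarrow0\qquad\text{as } r\to0 .
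\end{equation}

Fix $(x,\xi)$ and a unit vector $v$ in the plane $\xi$. Extend $v$ to a vector field $V$ by parallel transport along the geodesics issuing from $x$, and let $h=\chi(d_x^2/r^2)$. The first variation formula for the distance gives
$$
du_r(v)=-r^{-2}\int\langle\nabla h,V\rangle\,d\mu .
$$
At a point $(y,\xi')$, with normal components taken relative to $\xi'$, we have
$$
\langle\nabla h,V\rangle=\dv_{\xi'}(hV)-h\dv_{\xi'}V+\langle(\nabla h)^\perp,V^\perp\rangle .
$$
On $B_r(x)$ we have $|\nabla V|\le Cr$, $|V^\perp|\le C\theta$ and $|(\nabla h)^\perp|\le C|(\nabla d_x)^\perp|/d_x$. Applying \eqref{eq:firstvar} to $hV$, and using \eqref{eq:mono}, we obtain
$$
|du_r(v)|\le Cr+Cr^{-2}\int_{B_r(x)}\theta\,\Big(1+\frac{|(\nabla d_x)^\perp|}{d_x}\Big)\,d\lambda(y,\xi').
$$
By Cauchy--Schwarz, the integral in \eqref{eq:tangential} is therefore at most
$$
Cr+C\Big(r^{-4}\iint_{d<r}\theta^2\,d\lambda\,d\lambda\Big)^{1/2}\Big(\iint_{d<r}\Big(1+\frac{|(\nabla d_x)^\perp|^2}{d_x^2}\Big)d\lambda\,d\lambda\Big)^{1/2}.
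$$
The first factor is bounded, by Lemma~\ref{le:pairing} and \eqref{eq:mono}. The second tends to zero, by \eqref{eq:mono} and dominated convergence. This proves the claim.

Let $\beta$ be a $1$-form and $\psi$ a smooth function on $\R$. By \eqref{eq:tangential},
$$
T\big(\psi(u_r)\,d\beta\big)=-T\big(\psi'(u_r)\,du_r\wedge\beta\big)\longrightarrow0 ,
$$
so $\int\psi(\nu)\,d\beta(\xi)\,d\lambda=0$. This says that the push-forward by $\nu$ of the signed measure $d\beta(\xi)\,\lambda$ is zero. Hence the same identity holds with $\varphi$ in place of $\psi$.
\end{proof}

We call a class {\em nef} if it lies in $\cN(J)\cap\overline{\cK(J)}$. By Lemma~\ref{le:sullivan}, a nef class has non-negative square.

\begin{prop}\label{prop:NM}
Every curve of non-negative square is nef. A class $a$ lies in $\cK(J)$ if and only if it is positive on all non-zero nef classes and on all curves of negative square.
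\end{prop}

\begin{proof}
Let $T$ be a positive cycle. By Lemma~\ref{le:split},
$$
R={\bf 1}_{\{\nu=0\}}T\qquad\text{and}\qquad S_t={\bf 1}_{\{\nu\ge t\}}\,\nu^{-1}T\quad(t>0)
$$
are positive cycles, and by Fubini's theorem
\begin{equation}\label{eq:decomp}
[T]=[R]+\int_0^\infty[S_t]\,dt .
\end{equation}

By the differentiation theorem for Radon measures, $S_t$ has density $1$ at almost every point of its mass measure. Allard's rectifiability theorem \cite[5.5]{Al} then shows that $S_t$ is an integer rectifiable cycle, whose tangent planes are complex lines with their complex orientation. By the theorem of Rivi\`ere and Tian \cite{RT}, such a cycle is a finite sum of curves with positive multiplicities. Their hypothesis, that $J$ is locally compatible with a symplectic form, always holds in dimension four \cite{Le}.

We now show that $[R]$ is nef. Let $T'$ be a positive cycle with density $\nu'$. Lemma~\ref{le:pairing} and dominated convergence give
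$$
[R]\cdot[T']\ge-C\int_{\{\nu=0\}}\nu'\,d\mu .
$$
For $t>0$, the set $\{\nu'\ge t\}$ has finite two-dimensional Hausdorff measure. Its intersection with $\{\nu=0\}$ is therefore $\mu$-null, by the density theorems \cite[\S3]{Si}. So the integral vanishes, and $[R]\in\overline{\cK(J)}$ by Lemma~\ref{le:sullivan}.

A curve of non-negative square pairs non-negatively with all curves, by positivity of intersections, and with all nef classes. By \eqref{eq:decomp} it pairs non-negatively with $\cN(J)$, so it is nef.

Finally, a class $a$ as in the statement is positive on all curves. If $T\neq0$, then either $R\neq0$, or $S_t\neq0$ for all small $t$. Thus $a\cdot[T]>0$ by \eqref{eq:decomp}, and $a\in\cK(J)$. The converse is clear.
\end{proof}

\section{From almost complex structures to symplectic balls}\label{se:balls}

Fix $(M,\om)$ and $\bc$. A {\em marking} is a pair $(\phi,J)$. Here $\phi$ is the germ, at the $k$ centers, of a symplectic embedding of $B(\bc)$ in $M$, and $J$ is an $\om$-tame almost complex structure for which $\phi$ is holomorphic. Blowing up the images of the centers gives an almost complex manifold $(\tM,\tJ)$ with exceptional curves $E_1,\dots,E_k$. The structure $\tJ$ is tamed by small symplectic blow-ups of $\om$. We say that the marking {\em admits} $\bc$ if
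$$
[\om]-\sum c_jE_j\in\cK(\tJ).
$$

A closed $2$-form $\tau$ on $M$ is {\em $r$-standard} if it tames $J$ and if, near the rescaled balls $rB(\bc)$, the chart $\phi$ is holomorphic and $\phi^*\tau=r^{-2}\om_0$. Then $z\mapsto\phi(rz)$ embeds $B(\bc)$ symplectically in $(M,\tau)$. For a fixed $r$, the $r$-standard forms in a given class make up a convex set.

We will use the following {\em radial modification}. The $U(2)$-invariant K\"ahler forms on a round ball are the pull-backs of $\om_0$ by radial embeddings $z\mapsto h(|z|)z/|z|$. The number $\pi h(s)^2$ is the area of the disc of radius $s$ in a complex line through the origin. Suppose that $\tau$ tames $J$ and has this form on a ball around each center, and that these discs reach an area greater than $c_j$. By changing $h$ in the interior of the balls, we can make $\tau$ $r$-standard for any small $r$, without changing its class. In the same way, an $r_1$-standard form is the starting point of a path of $r$-standard forms, $0<r\le r_1$. This path can be chosen to depend smoothly on parameters.

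The next lemma is a form of the blow-down construction of \cite{MP}; see also \cite{EV1} for taming forms.

\begin{lemma}\label{le:blowdown}
If $a\in H^2(M;\R)$ and $a-\sum c_jE_j\in\cK(\tJ)$, then the class $a$ contains an $r$-standard form for all small $r$.
\end{lemma}

\begin{proof}
Since $\cK(\tJ)$ is open, there is a taming form $\widetilde\tau$ in a class $a-\sum c_j'E_j$ with $c_j'>c_j$. We work near one exceptional curve $E$ and drop the index. Let $q$ be the projection of a neighborhood of $E$ onto $E=\CP^1$, and put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Write $\widetilde\tau|_E=c'\om_{FS}+dd^cf$, where $\om_{FS}$ has area $1$, and set
$$
u=c'\log|z|^2+f\circ q+|z|^2 .
$$
The form $dd^cu$ extends across $E$ to a K\"ahler form $\om_1$ with $\om_1|_E=\widetilde\tau|_E$. By the relative Poincar\'e lemma, $\widetilde\tau-\om_1=d\beta$ near $E$, with $|\beta|\le C|z|$.

Take a cut-off function $\chi(|z|)$ with values in $[0,1]$, equal to $0$ near $E$ and to $1$ outside a small neighborhood of $E$, such that $|d\chi|\le\eps/|z|$. The form
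$$
\om_1+d(\chi\beta)=(1-\chi)\om_1+\chi\widetilde\tau+d\chi\wedge\beta
$$
tames $\tJ$ when $\eps$ is small. So we may assume that $\widetilde\tau=dd^cu$ for $0<|z|\le\delta$.

Fix $c''\in(c,c')$, and let $v=c''\log(|z|^2+t^2)-\Lambda$ with $0<t\le\delta$. Choose $\Lambda$ so that $v<u-1$ near $|z|=\delta$ for all these $t$. Since $c''<c'$, there is a $\delta'>0$, independent of $t$, such that $v>u+1$ for $|z|\le\delta'$. A regularized maximum of $u$ and $v$ is smooth and strictly plurisubharmonic on the whole ball $|z|\le\delta$. Its $dd^c$, extended by $\widetilde\tau$, is a form on $M$ that tames $J$ and lies in the class $a$. On $|z|\le\delta'$ this form is $U(2)$-invariant, and the disc of radius $\delta'$ has area $c''\delta'^2/(\delta'^2+t^2)$. This exceeds $c$ for small $t$, and the radial modification applies.
\end{proof}

The lemma shows in particular that the orthogonal projection $H^2(\tM;\R)\to H^2(M;\R)$ maps $\cK(\tJ)$ into $\cK(J)$. It also maps $\cN(\tJ)$ into $\cN(J)$, since positive cycles can be pushed forward. Therefore
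\begin{equation}\label{eq:nefdown}
b-\textstyle\sum m_jE_j\ \text{ nef for }\tJ\quad\Longrightarrow\quad b\ \text{ nef for }J\ \text{ and }\ b^2\ge\sum m_j^2 .
\end{equation}

We now pass to families, which we take to be smooth. Let $P$ be a compact manifold, and let $\iota_s\in\Emb_\om(\bc,M)$ be given for $s\in\partial P$. We extend these embeddings to slightly larger balls. A family of markings $(\phi_s,J_s)$, $s\in P$, is {\em adapted} to $\iota$ if, for $s\in\partial P$, the germ of $\iota_s$ is $\phi_s$ and $\iota_s$ is $J_s$-holomorphic near $B(\bc)$. In such a family, the charts are required to be defined and holomorphic on a common neighborhood of the centers.

Any extension of ${\rm jet}\circ\iota$ to a map $P\to\Fr_k(M)$ is the jet of an adapted family. Indeed, the germs are provided by Darboux's theorem with parameters, and the structures $J_s$ by the contractibility of the space of linear tame complex structures.

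\begin{prop}\label{prop:extension}
Suppose that all the markings of an adapted family admit $\bc$. Then $\iota$ extends to a map $P\to\Emb_\om(\bc,M)$ whose jet is homotopic, relative to $\partial P$, to the jet of $\phi$.
\end{prop}

\begin{proof}
We may assume that the family is constant in the normal direction on a collar of $\partial P$. For $s\in\partial P$, the form $\om$ itself is $1$-standard.

For any $s_0\in P$, Lemma~\ref{le:blowdown} gives a form in the class $[\om]$ that is $r$-standard at $s_0$, for some $r$. Transport it by diffeomorphisms close to the identity that carry $\phi_{s_0}$ to $\phi_s$ near the centers. Since taming is an open condition, we get $r$-standard forms for all $s$ near $s_0$. Cover $P$ by finitely many such neighborhoods, and use the radial modification to pass to a common small value $r_0$. On the outer half of the collar, use it also to go from $(\om,1)$ to an $r_0$-standard form.

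By convexity, a partition of unity now yields a function $r(s)$ and $r(s)$-standard forms $\tau_s$ in the class $[\om]$, with $r=1$ and $\tau_s=\om$ on $\partial P$. The forms $\om_{s,t}=(1-t)\om+t\tau_s$ are cohomologous, and they are symplectic because they tame $J_s$. Moser's argument gives isotopies $f_{s,t}$ with $f_{s,t}^*\om=\om_{s,t}$, which are the identity for $s\in\partial P$. Define
$$
\iota_s(z)=f_{s,1}\big(\phi_s(r(s)z)\big).
$$
This is the required extension. The symplectic frames
$$
\big(1-t+t\,r(s)^{-2}\big)^{-1/2}\,d(f_{s,t}\circ\phi_s)_0
$$
give the homotopy of jets.
\end{proof}

\section{The homotopy types of $\Emb_\om(\bc,M)$ and $\Im\Emb_\om(\bc,M)$}\label{se:homtype}

We recall the facts about curves and basic classes that we need. If a curve $C$ has geometric genus $g$, the adjunction formula \cite{MS} reads
$$
C^2+K\cdot C=2g-2+2\delta,\qquad\delta\ge0,
$$
and $\delta=0$ exactly when $C$ is embedded. The deformation problem of $C$ has index $2(g-1-K\cdot C)$. In a generic one-parameter family of almost complex structures, only curves of index at least $-1$ occur. Then $g-1\ge K\cdot C$, and hence $C^2\ge g-1+2\delta$. Thus:

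\smallskip\NI
(G) {\em Along a generic path of tame almost complex structures, every curve of negative square is an embedded sphere of square $-1$.}

\smallskip
For a path of markings, (G) holds on the blow-ups even if $J_s$ is perturbed only outside the balls where it is prescribed. The reason is that the $E_j$ are the only curves contained in the blow-ups of those balls.

A curve $\tC\subset\tM$ other than the $E_j$ projects to a curve $C\subset M$. Its class is $C-\sum m_jE_j$, where the $m_j$ are non-negative integers. The adjunction formula for $\tC$ gives
\begin{equation}\label{eq:mult}
m_j(m_j-1)\le C^2+K\cdot C+2 .
\end{equation}

Suppose now that $b^+(M)>1$. Taubes \cite{T1,T2} proved that the canonical class $K$ of a symplectic form $\om'$ is a basic class, and that $|\kappa\cdot[\om']|\le K\cdot[\om']$ for every basic class $\kappa$. All the forms that tame a given $J$ have the same canonical class. Passing to the closure of $\cK(J)$, we get
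\begin{equation}\label{eq:taubes}
K\cdot b\ \ge\ \|b\|\ \ge\ \rho(M)\sqrt{b^2}\qquad\text{for every nef class }b .
\end{equation}
The essential feature of this inequality is that it does not depend on $J$. If $M$ is full, we also have $K\cdot b>0$ for every non-zero nef class.

\begin{proof}[Proof of Theorem~\ref{thm:main}, 1.a)]
Let $\Gamma$ be the closed cone of all $b$ with $b^2\ge0$ and $\|b\|\le K\cdot b$. Let $\cO$ be the set of classes that are positive on $\Gamma\setminus\{0\}$. It is an open convex cone, and it contains $K$ because $M$ is full. By \eqref{eq:taubes}, $\Gamma$ contains the nef classes of every tamed $J$ with canonical class $K$.

Let $\om_s$, $s\in[0,1]$, be a path of symplectic forms with canonical class $K$, and let $J_s$ be a generic path of $\om_s$-tame structures. Since $M$ is minimal, (G) shows that no $J_s$ has a curve of negative square. By Proposition~\ref{prop:NM}, $\cO\subset\cK(J_s)$ for all $s$.

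In particular, each $a\in\cO$ contains a form that tames $J_0$. The segment from this form to $\om_0$ is a deformation, which proves existence. Suppose next that $[\om_0]=[\om_1]=a\in\cO$. Each $J_s$ is tamed by a form in the class $a$, which also tames the neighboring structures. A partition of unity on $[0,1]$ gives a path of $J_s$-taming forms in the class $a$ from $\om_0$ to $\om_1$. This is an isotopy.
\end{proof}

\begin{lemma}\label{le:nef}
Let $M$ be full, let $\om$ be canonical, and assume that $\sum c_j^2<\rho^2$. Then, for every marking, the class $\widetilde a=K-\sum c_jE_j$ is positive on all non-zero nef classes of $\tJ$.
\end{lemma}

\begin{proof}
Let $\widetilde b=b-\sum m_jE_j$ be nef and non-zero. By \eqref{eq:nefdown}, $b$ is nef and non-zero, and $b^2\ge\sum m_j^2$. By Cauchy--Schwarz and \eqref{eq:taubes},
$$
\widetilde a\cdot\widetilde b=K\cdot b-\sum c_jm_j\ \ge\ K\cdot b-\Big(\sum c_j^2\Big)^{1/2}\sqrt{b^2}\ \ge\ \Big(1-\frac{(\sum c_j^2)^{1/2}}{\rho}\Big)K\cdot b\ >\ 0 .\qedhere
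$$
\end{proof}

Since $\widetilde a\cdot E_j=c_j>0$, Proposition~\ref{prop:NM} shows that a marking admits $\bc$ as soon as $\widetilde a$ is positive on the curves $\tC\neq E_j$ of negative square.

\begin{proof}[Proof of Theorem~\ref{thm:main}, 1.b)]
Consider a marking that belongs to a generic path. By (G), a curve $\tC\neq E_j$ of negative square is a sphere of square $-1$. Therefore
$$
C^2=\sum m_j^2-1,\qquad K\cdot C=-1-\sum m_j .
$$
On the other hand $K\cdot C=\int_C\om>0$, because $\om$ is canonical and tames $J$. So there is no such curve, and the marking admits $\bc$.

Proposition~\ref{prop:extension}, with $P$ a point, shows that $\Emb_\om(\bc,M)$ is not empty. Given two embeddings, join their jets by a path in the connected space $\Fr_k(M)$, and choose a generic adapted path of markings over it. The same proposition, with $P=[0,1]$, joins the two embeddings. Isotopic embeddings of balls differ by a Hamiltonian diffeomorphism of $M$, so they have symplectomorphic blow-ups.
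\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, 1.c)]
We show that {\em every} marking admits $\bc$. Lemma~\ref{le:nef} applies, since $\sum c_j<\rho$. Let $\tC\neq E_j$ be a curve. The area $n=K\cdot C$ of $C$ is a positive integer. We have $C^2\le n^2/\rho^2$: this is trivial if $C^2<0$, and otherwise $C$ is nef and \eqref{eq:taubes} applies. Put $x=n/\min(1,\rho)\ge n\ge1$. By \eqref{eq:mult},
$$
m_j(m_j-1)\le x^2+x+2 .
$$
This forces $m_j\le2x$. Otherwise we would have both $m_j\ge3$ and $m_j^2-m_j<\frac14m_j^2+\frac12m_j+2$, which is impossible. It follows that
$$
\widetilde a\cdot\tC=n-\sum c_jm_j\ \ge\ n-2x\sum c_j\ >\ 0 .
$$

Proposition~\ref{prop:extension} now applies to every adapted family parametrized by a disc of any dimension. This says exactly that ${\rm jet}$ is a weak homotopy equivalence. The statement about $\Im\Emb_\om(\bc,M)$ follows by comparing fibrations, because $\Symp(B^4(c))$ retracts to $U(2)$; see \cite{LP} and \cite[\S3]{AKP}.
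\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix a norm $|\cdot|$ on $H^2(M;\R)$ and an $\om$-tame structure $J_*$. Closed forms supported in $Z$ represent all of $H^2(M;\R)$. So there is a neighborhood of $0$ in $H^2(M;\R)$ all of whose classes have a representative $\eta$, supported in $Z$, such that $\om+\eta$ tames $J_*$. These forms $\om+\eta$ tame every $\om$-tame $J$ that agrees with $J_*$ on $Z$. Hence there is a $\delta>0$ such that, for all these $J$,
$$
[\om]\cdot b\ge\delta|b|\qquad\text{for all }b\in\cN(J).
$$

Consider a marking with centers in $M\setminus Z$ and with $J=J_*$ on $Z$. Let $b-\sum m_jE_j$ be either a non-zero nef class or the class of a curve other than the $E_j$. Then $b$ is a non-zero element of $\cN(J)$, and $|m_j|\le\Lambda|b|$ for a constant $\Lambda$ that depends only on $(M,\om)$ and the norm. For nef classes, this follows from \eqref{eq:nefdown}. For curves, it follows from \eqref{eq:mult}, since non-zero integral classes have norm bounded away from zero. Therefore
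$$
[\om]\cdot b-\sum c_jm_j\ \ge\ \Big(\delta-\Lambda\sum c_j\Big)|b| .
$$
By Proposition~\ref{prop:NM}, the marking admits $\bc$ when $\sum c_j<\eps=\delta/\Lambda$.

Let $P=Q\times[0,1]$. All the given balls and all the frames of the homotopy lie in $M\setminus Z$. So we can choose an adapted family of markings with $J_s=J_*$ on $Z$, and apply Proposition~\ref{prop:extension}.
\end{proof}

\section{A full manifold with $b^+=7$}\label{se:example}

It remains to prove part 2) of Theorem~\ref{thm:main}. We will find, in the elliptic surface $E(4)$, six disjoint configurations of Lagrangian spheres, each carrying one positive direction of the intersection form. The fiber and a section carry the seventh. A surgery inside each of these seven pieces will produce a class of square $1$, and each signed sum of the seven classes will be basic.

The configurations play the role of the disjoint nuclei of Gompf and Mrowka \cite{GM}. The idea of producing several canonical classes by reversing the orientations of Lagrangian surfaces is due to McMullen and Taubes \cite{MT} and Smith \cite{Sm}.

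\subsection{The fibration}

Let $T=\R^2/\Z^2$, with the form $dx\wedge dy$. A symplectomorphism $f$ of $T$ that fixes $0$ has a lift $z\mapsto Az+p(z)$ that fixes $0$, with $p$ periodic. Let $\bar f$ be the affine map $z\mapsto Az+\int_Tp$. Since $f$ preserves area, $f\mapsto\bar f$ is a homomorphism. If $\bar f=\id$, then $f$ is isotopic to the identity through symplectomorphisms fixing $0$, and this isotopy has zero flux. So $f$ is the end of a Hamiltonian isotopy along which $0$ describes a contractible loop.

Choose two distinct horizontal circles $a_1,a_2$ very close to $\{y=\frac12\}$, and two distinct vertical circles $b_1,b_2$ very close to $\{x=\frac12\}$. We use the same letters for the positive Dehn twists along these circles, supported in thin annuli and symmetric about their cores. Consider the words
$$
U=a_1a_1\,b_2\,a_2a_2\,b_1,\qquad V=b_1b_1\,a_2\,b_2b_2\,a_1 .
$$
The standard generators of $SL(2,\Z)$ satisfy $(a^2b)^2=(b^2a)^2=-1$. Hence $\bar U$ and $\bar V$ are point reflections, whose centers are close to $0$. Translating all four circles by a small vector $w$ translates these centers by $w$. Let $U_i,V_i$ be the words obtained by a translation $w_i$. Starting from $w_0=0$, we can choose small vectors $w_1,\dots,w_4$ successively so that
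$$
\overline{V_{i-1}U_i}=\id,\qquad i=1,\dots,4 .
$$

For each $i$, glue standard local models \cite[\S1]{Se} to a product $\Delta\times T$, where $\Delta$ is a disc, along twelve disjoint paths, so that the vanishing cycles are the letters of $V_{i-1}U_i$. Close up the fibration with the Hamiltonian isotopy above. We obtain a Lefschetz fibration $Y_i\to S^2$ with a closed $2$-form that is symplectic on the fibers and equal to $dx\wedge dy$ over $\Delta$. It has a section which, over $\Delta$ and near the vanishing paths, is the constant section $0$.

In the disc $\Delta$ of $Y_i$, choose disjoint smaller discs $\Delta_i^-$ and $\Delta_i^+$. Prolong the six paths of $V_{i-1}$ to $\partial\Delta_i^-$ and the six paths of $U_i$ to $\partial\Delta_i^+$, keeping them disjoint. For $i=1,2,3$, remove $\Delta_i^+$ and $\Delta_{i+1}^-$, and join their boundaries by a {\em neck} $(\R/\Z)\times[0,1]$ over which the fibration and the form are products.

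The result is a relatively minimal genus one Lefschetz fibration over $S^2$ with $48$ singular fibers. Its total space is $E(4)$, and $b^+=7$ \cite{GS}. Adding a large multiple of an area form on the base gives a symplectic form for which the fiber $F$ and the section $\sigma$ are symplectic. The canonical class is $2F$, and $\sigma^2=-4$.

\subsection{The spheres}

Fix one of the three necks, with coordinates $(\vartheta,s)$. The paths of $U_i$ arrive at $s=0$ and those of $V_i$ arrive at $s=1$, in opposite cyclic orders. For each doubled letter, keep only one of its two paths. We may then assume that, on both ends of the neck, the remaining paths arrive at $\vartheta=0,\frac14,\frac12,\frac34$ with vanishing cycles $a_1,b_2,a_2,b_1$ respectively (translated by $w_i$). Join them across the neck by the arcs
$$
\alpha_1:\ \vartheta=0,\qquad\beta_2:\ \vartheta=\tfrac14,\qquad\alpha_2:\ \vartheta=\tfrac12+3s,\qquad\beta_1:\ \vartheta=\tfrac34+3s .
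$$
For $m=1,2$, the annulus $\alpha_m\times a_m$ and the two thimbles at its ends form a Lagrangian sphere $S_m$. In the same way, $\beta_m\times b_m$ gives a Lagrangian sphere $S_m'$. These four spheres meet as follows.
\begin{itemize}
\item The arcs $\alpha_m$ and $\beta_m$ cross three times, always with the same sign, and $a_m$ meets $b_m$ once. So $S_m$ and $S_m'$ meet transversally in three points of the same sign.
\item The arcs $\alpha_1,\beta_2$ are disjoint, and so are $\alpha_2,\beta_1$.
\item The arcs $\alpha_1,\alpha_2$ cross, but the circles $a_1,a_2$ are disjoint. The same holds for $\beta_1,\beta_2$ and $b_1,b_2$.
\end{itemize}
Hence $S_1\cup S_1'$ is disjoint from $S_2\cup S_2'$.

Each of the four spheres has exactly one end at a doubled letter. Join the two critical values of that letter by an arc which runs alongside their two vanishing paths, and which meets the paths that we kept only at one endpoint. In the local model $z_1z_2$, the vanishing cycle along any path is the circle $|z_1|=|z_2|$. So the two vanishing cycles agree along this arc, and they define another Lagrangian sphere. It meets the given sphere transversally at one point, the common critical point, and it meets no other sphere.

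The three necks thus provide six disjoint configurations $t\cup S\cup S'\cup t'$ of Lagrangian spheres of square $-2$. They are all disjoint from $\sigma$, and they are orthogonal to $F$. Each can be oriented so that
$$
t\cdot S=1,\qquad S\cdot S'=3,\qquad S'\cdot t'=1,
$$
with all intersection points positive. This can be done in exactly two ways, which are opposite. We fix one for each configuration.

\subsection{The surgery}

Let $\eps=(\eps_1,\dots,\eps_6)\in\{\pm1\}^6$, and reverse the orientations in the $l$-th configuration if $\eps_l=-1$. The intersection matrix of a configuration has determinant $-27$, so the $24$ spheres are linearly independent in homology. Choose a cohomology class equal to $1$ on each of them.

This class has a representative $\eta$ that is positive on each sphere. To see this, take area forms of total area $1$ on the spheres. As the intersections are transverse, they extend to a closed form on a neighborhood of the configurations. There it differs from any representative of our class by an exact form, whose primitive can be cut off.

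After we add a small multiple of $\eta$ to the symplectic form, all the spheres are symplectic. After a small isotopy, their intersections are also symplectically orthogonal \cite[Lemma 2.3]{Go}. Now blow up the three points of $S\cap S'$ in each configuration. The proper transforms $u,u'$ of $S,S'$ are disjoint symplectic spheres of square $-5$. We obtain twelve disjoint chains $u\cup t$, $u'\cup t'$ of type $(-5,-2)$, together with the sphere $\sigma$ of square $-4$. These are the configurations $C_3$ and $C_2$ of Fintushel and Stern \cite{FS2}. By Symington's theorem \cite{Sy}, the rational blow-down $N$ of all thirteen carries a symplectic form $\om_\eps$, which agrees with the previous form away from the chains.

The smooth manifold $N$ does not depend on $\eps$. Indeed, reversing both spheres at an intersection point replaces a chart in which they are the complex coordinate axes by its complex conjugate. This gives the same blow-up and the same proper transforms, and it changes the sign of the exceptional class. Moreover, the rational blow-down does not depend on the gluing maps, since every diffeomorphism of the boundary extends over the rational ball \cite{FS2}.

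The space $H^2(N;\R)$ is isometric to the orthogonal complement of the thirteen chains in the cohomology of the blow-up. In particular $b^+(N)=7$.

\begin{prop}\label{prop:basic}
There are classes $A_0,\dots,A_6\in H^2(N;\R)$, pairwise orthogonal and of square $1$, such that $A_0+\sum_{l=1}^6\eps_lA_l$ is a basic class for every $\eps$.
\end{prop}

\begin{proof}
Let $e_l$ be the sum of the three exceptional classes of the $l$-th configuration, for $\eps_l=1$. Before the rational blow-down, the canonical class is $2F+\sum\eps_le_l$. The canonical class of $\om_\eps$ has the same restriction to the complement of the chains, so it is the orthogonal projection of this class. It is basic, by Taubes' theorem \cite{T1}.

In the $l$-th configuration we have $e_l\cdot u=e_l\cdot u'=3$ and $e_l\cdot t=e_l\cdot t'=0$. The projections of $2F$ and $e_l$ are therefore
$$
A_0=2F+\tfrac12\sigma,\qquad A_l=e_l+\tfrac23(u+u')+\tfrac13(t+t').
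$$
These classes are pairwise orthogonal. Their squares are $A_0^2=2F\cdot A_0=1$ and $A_l^2=e_l\cdot A_l=-3+4=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, 2)]
Fix one of the forms $\om_\eps$, and blow down a maximal collection of exceptional spheres. The resulting symplectic manifold $M$ has $b^+=7$, and it is minimal in the smooth sense \cite{T3,Li}. By the blow-up formula \cite{FS1}, the orthogonal projection $H^2(N;\R)\to H^2(M;\R)$ maps basic classes to basic classes. Its kernel is negative definite, so it does not decrease squares.

The image of the span of $A_0,\dots,A_6$ is therefore a positive definite subspace of dimension $7$, and by Proposition~\ref{prop:basic} it is spanned by basic classes. Thus $M$ is full. Finally, let $b\in H^2(M;\R)\subset H^2(N;\R)$ with $b^2\geq 0$. The $A_l$ form an orthonormal basis of a maximal positive subspace of $H^2(N;\R)$, so
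$$
\|b\|\ \ge\ \sum_{l=0}^6|A_l\cdot b|\ \ge\ \Big(\sum_{l=0}^6(A_l\cdot b)^2\Big)^{1/2}\ \ge\ \sqrt{b^2}.
$$
Hence $\rho(M)\ge1$.
\end{proof}

\begin{rmk}
For this manifold, with a canonical form, Theorem~\ref{thm:main} says that the space of symplectic balls of capacity $c$ is non-empty and connected for all $c<1$. For $c<\frac12$, the space of unparametrized balls has the weak homotopy type of $M$, as it does in $S^2\times S^2$ below the critical value.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Al} W. K. Allard, On the first variation of a varifold, {\em Ann. of Math.} 95 (1972), 417--491.

\bibitem{AKP} S. Anjos, J. K\c{e}dra and M. Pinsonnault, Embedding more than 8 symplectic balls in $\CP^2$, arXiv:2605.24161.

\bibitem{AL} S. Anjos and F. Lalonde, The homotopy type of the space of symplectic balls in $S^2\times S^2$ above the critical value, arXiv preprint, 2004.

\bibitem{ALP} S. Anjos, F. Lalonde and M. Pinsonnault, The homotopy type of the space of symplectic balls in rational ruled 4-manifolds, {\em Geom. Topol.} 13 (2009), 1177--1227.

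\bibitem{BGV} N. Berline, E. Getzler and M. Vergne, {\em Heat kernels and Dirac operators}, Springer, 1992.

\bibitem{Bu} N. Buchdahl, On compact K\"ahler surfaces, {\em Ann. Inst. Fourier} 49 (1999), 287--302.

\bibitem{EV1} M. Entov and M. Verbitsky, Unobstructed symplectic packing for tori and hyperk\"ahler manifolds, {\em J. Topol. Anal.} 8 (2016), 589--626.

\bibitem{EV2} M. Entov and M. Verbitsky, K\"ahler-type embeddings of balls into symplectic manifolds, {\em J. Assoc. Math. Res.} 1 (2023), 16--119.

\bibitem{FS1} R. Fintushel and R. Stern, Immersed spheres in 4-manifolds and the immersed Thom conjecture, {\em Turkish J. Math.} 19 (1995), 145--157.

\bibitem{FS2} R. Fintushel and R. Stern, Rational blowdowns of smooth 4-manifolds, {\em J. Differential Geom.} 46 (1997), 181--235.

\bibitem{Go} R. Gompf, A new construction of symplectic manifolds, {\em Ann. of Math.} 142 (1995), 527--595.

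\bibitem{GM} R. Gompf and T. Mrowka, Irreducible 4-manifolds need not be complex, {\em Ann. of Math.} 138 (1993), 61--111.

\bibitem{GS} R. Gompf and A. Stipsicz, {\em 4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem{LP} F. Lalonde and M. Pinsonnault, The topology of the space of symplectic balls in rational 4-manifolds, {\em Duke Math. J.} 122 (2004), 347--397.

\bibitem{La} A. Lamari, Le c\^one k\"ahl\'erien d'une surface, {\em J. Math. Pures Appl.} 78 (1999), 249--263.

\bibitem{Le} M. Lejmi, Strict nearly K\"ahler 6-manifolds are not compatible with symplectic forms, {\em C. R. Math. Acad. Sci. Paris} 343 (2006), 759--762.

\bibitem{Li} T.-J. Li, Smoothly embedded spheres in symplectic 4-manifolds, {\em Proc. Amer. Math. Soc.} 127 (1999), 609--613.

\bibitem{LL} T.-J. Li and A.-K. Liu, Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$, {\em J. Differential Geom.} 58 (2001), 331--370.

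\bibitem{LN} T.-J. Li and S. Ning, The spaces of K\"ahler and holomorphically tamed symplectic forms on closed 4-manifolds, arXiv:2607.18778.

\bibitem{Mc} D. McDuff, From symplectic deformation to isotopy, in {\em Topics in symplectic 4-manifolds}, International Press, 1998, 85--99.

\bibitem{MP} D. McDuff and L. Polterovich, Symplectic packings and algebraic geometry, {\em Invent. Math.} 115 (1994), 405--434.

\bibitem{MS} D. McDuff and D. Salamon, {\em $J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{MT} C. McMullen and C. H. Taubes, 4-manifolds with inequivalent symplectic forms and 3-manifolds with inequivalent fibrations, {\em Math. Res. Lett.} 6 (1999), 681--696.

\bibitem{OAI} OpenAI, Taming implies compatibility on four-manifolds, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{RT} T. Rivi\`ere and G. Tian, The singular set of 1-1 integral currents, {\em Ann. of Math.} 169 (2009), 741--794.

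\bibitem{Se} P. Seidel, A long exact sequence for symplectic Floer cohomology, {\em Topology} 42 (2003), 1003--1063.

\bibitem{Si} L. Simon, {\em Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Sm} I. Smith, On moduli spaces of symplectic forms, {\em Math. Res. Lett.} 7 (2000), 779--788.

\bibitem{Su} D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, {\em Invent. Math.} 36 (1976), 225--255.

\bibitem{Sy} M. Symington, Symplectic rational blowdowns, {\em J. Differential Geom.} 50 (1998), 505--518.

\bibitem{T1} C. H. Taubes, The Seiberg--Witten invariants and symplectic forms, {\em Math. Res. Lett.} 1 (1994), 809--822.

\bibitem{T2} C. H. Taubes, More constraints on symplectic forms from Seiberg--Witten invariants, {\em Math. Res. Lett.} 2 (1995), 9--13.

\bibitem{T3} C. H. Taubes, ${\rm SW}\Rightarrow{\rm Gr}$: from the Seiberg--Witten equations to pseudo-holomorphic curves, {\em J. Amer. Math. Soc.} 9 (1996), 845--918.

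\bibitem{Zh} W. Zhang, The curve cone of almost complex 4-manifolds, {\em Proc. London Math. Soc.} 115 (2017), 1227--1275.

\end{thebibliography}

\end{document}
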